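\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem}{Theorem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\card}{card}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title[Cone Types and Exactness]{Cone Types and Exactness\\ of Discrete Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a graph with a bounded number of geodesic cones at each vertex has Property~A. Consequently every group with the falsification by fellow traveler property is exact, and satisfies the Novikov and coarse Baum--Connes conjectures.
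\end{abstract}
\maketitle

\section{Introduction}

Cone types were introduced by J.~Cannon to describe the recursive structure of cocompact groups of hyperbolic isometries \cite{cannon}. Let $X$ be the vertex set of a connected, locally finite graph, and let $X'$ consist of the vertices and the midpoints of the edges, with the path metric. For vertices $y$ and $v$, the {\it cone\/} at $v$ as seen from $y$ is
\begin{equation}
\label{eq:cone}
  C(y,v)=\{\, z\in X' : d(y,z)=d(y,v)+d(v,z) \,\}.
\end{equation}
We say that $X$ has {\it boundedly many cones\/} if
\begin{equation*}
  M(X)=\sup_{v\in X}\ \card\{\, C(y,v) : y\in X \,\}
\end{equation*}
is finite. The standard sufficient conditions for this are reviewed in an appendix.

The best known of them is due to W.~Neumann and M.~Shapiro \cite{ns}. A graph has the {\it falsification by fellow traveler property\/} (FFTP) if there is a $k$ such that every non-geodesic edge path is $k$-fellow traveled by a shorter path with the same endpoints. A finitely generated group has FFTP if one of its Cayley graphs does. Examples include hyperbolic, virtually abelian and geometrically finite hyperbolic groups \cite{ns}, Garside groups \cite{holt}, Artin groups of large type \cite{hr} and Dyer groups \cite{howarth}. Weakly modular graphs and graphs with convex balls also have FFTP \cite{ccg}. The property has strong combinatorial consequences.

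\begin{theorem}[\cite{ns,elder1}]
If a Cayley graph of $\Gamma$ has FFTP, then its geodesic words form a regular language, and $\Gamma$ is finitely presented with at most quadratic Dehn function.
\end{theorem}

Our concern is with analytic consequences. A graph $X$ of bounded degree has G.~Yu's {\it Property~A\/} if for every $\eps>0$ there are a number $S$ and probability measures $\xi_x$ on $X$, for $x\in X$, such that
\begin{equation}
\label{eq:A}
  \operatorname{supp}\xi_x\subseteq B(x,S), \qquad
  \|\xi_x-\xi_{x'}\|_1\leq\eps \quad\text{whenever $d(x,x')=1$}
\end{equation}
(see \cite{yu,higson-roe}). A countable group is {\it exact\/} if its reduced $C^*$-algebra is exact. The two notions are tied to each other, and to topology, as follows.

\begin{theorem}[\cite{yu,higson-roe,higson,gk,ozawa}]
A finitely generated group is exact if and only if its Cayley graphs have Property~A. Such a group embeds coarsely in Hilbert space and satisfies the coarse Baum--Connes conjecture. Every countable exact group satisfies the Novikov conjecture.
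\end{theorem}

Does FFTP imply exactness? This is known for several families, by arguments particular to each: hyperbolic groups \cite{adams}, Coxeter groups \cite{dj}, CAT(0) cubical groups \cite{bcgnw} and two-dimensional systolic groups \cite{ho}. The closest recent work is that of Blufstein, Chepoi, Gui and Osajda \cite{bcgo}, who treat the ``fit'' systolic complexes, and with them the Artin groups of large type; see also \cite{bcgo2}. They record that even coarse embeddability is unknown for general systolic groups. The proofs in \cite{bcgnw,ho,bcgo} depend on polynomial growth of metric intervals, which can fail in a graph with FFTP. To our knowledge, none of exactness, coarse embeddability and the Novikov conjecture has been established for FFTP groups in general. We show that a bound on the number of cones is all that is needed.

\begin{thm}
\label{thm:main}
A graph $X$ with boundedly many cones has bounded degree and Property~A. The radius $S$ in \eqref{eq:A} can be chosen to depend only on $M(X)$ and $\eps$.
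\end{thm}

\begin{cor}
\label{cor:main}
A group acting properly on a bounded degree graph with FFTP is exact. In particular, every group with FFTP is exact, embeds coarsely in Hilbert space, and satisfies the Novikov and coarse Baum--Connes conjectures.
\end{cor}

We use the cones to arrange the vertices of $X$ as the leaves of a rooted tree. A leaf near $x$ is then selected by a sequence of random choices at geometrically increasing scales, so that the chances of separating $x$ from a neighbor form a convergent series with small sum. The bound on the number of cones forces the sequence to stop.

\section{The definition of the splitting time}

All graphs are connected, locally finite and without loops or multiple edges. We write $B(x,R)$ for the set of vertices within distance $R$ of $x$, and $\N=\{0,1,2,\dots\}$. We begin with some values of $M(X)$.

\begin{ex}
A tree of degree at most $k$ has $M(X)\leq k+1$. The standard Cayley graph of $\Z^n$ has $M(X)=3^n$, since $C(y,v)$ records the signs of the coordinates of $v-y$. A cycle of length $n$ has $M(X)=n$.
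\end{ex}

\begin{ex}
The strong product of a trivalent tree and a line is a Helly graph. It is therefore weakly modular \cite{ccho}, has FFTP \cite{ccg}, and has boundedly many cones (see Propositions~\ref{prop:fftp} and~\ref{prop:stable}). The interval between $(v,0)$ and $(v,2n)$ contains a ball of radius $n$ in the tree, so intervals grow exponentially.
\end{ex}

A cone remembers the cones that lie beyond it, and it also shows the way back to its source. The second fact is our reason for including midpoints in \eqref{eq:cone}.

\begin{prop}
\label{prop:basic}
Let $p$, $q$ and $u$ be vertices with $C(p,u)=C(q,u)$.
\begin{enumerate}
\item If $v$ is a vertex of this cone, then $C(p,v)=C(q,v)$.
\item A neighbor of $u$ is closer to $p$ than $u$ is if and only if it is closer to $q$ than $u$ is.
\end{enumerate}
\end{prop}
\begin{proof}
If $v\in C(p,u)$ and $z\in X'$, then
\begin{equation*}
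  d(p,z)\leq d(p,u)+d(u,z)\leq d(p,u)+d(u,v)+d(v,z)=d(p,v)+d(v,z).
\end{equation*}
The point $z$ lies in $C(p,v)$ exactly when both inequalities are equalities. Thus $C(p,v)=C(p,u)\cap C(u,v)$, and (i) follows.

If $m$ is the midpoint of an edge $uw$, then $d(p,m)=\frac12+\min\{d(p,u),d(p,w)\}$. So $d(p,w)<d(p,u)$ if and only if $m\notin C(p,u)$. This gives (ii).
\end{proof}

By (ii), distinct neighbors $p$ of $u$ have distinct cones $C(p,u)$. Hence the degree of $X$ is at most $M(X)$.

\begin{defn}
A \emph{hierarchy} on $X$ is a symmetric function $\sigma\colon X\times X\to\N\cup\{\infty\}$ such that $\sigma(y,p)=\infty$ if and only if $y=p$, and
\begin{equation}
\label{eq:ultra}
  \sigma(y,q)\geq\min\{\,\sigma(y,p),\sigma(p,q)\,\}, \quad\text{for all $y$, $p$, $q\in X$.}
\end{equation}
The \emph{class} of $y$ at time $t\in\N$ is $[y]_t=\{\,p:\sigma(y,p)>t\,\}$, and $[y]_\infty=\{y\}$.
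\end{defn}

For each $t$ the classes partition $X$. These partitions become finer as $t$ increases, and $\sigma(y,p)$ is the time at which $y$ and $p$ are first separated.

Fix a base vertex $o$ and an ordering of the neighbors of each vertex. For $y\in X$ define a geodesic $\gamma_y(t)$, $0\leq t\leq d(o,y)$, by setting $\gamma_y(0)=o$ and letting $\gamma_y(t+1)$ be the first neighbor of $\gamma_y(t)$ that is closer to $y$.

\begin{defn}
\label{def:split}
The \emph{splitting time} of distinct vertices $y$ and $p$ is
\begin{equation*}
  \sigma(y,p)=\min\{\, t : C(p,\gamma_y(t))\neq C(y,\gamma_y(t)) \,\}.
\end{equation*}
We put $\sigma(y,y)=\infty$.
\end{defn}

The set in this definition contains $t=d(o,y)$, because $p$ belongs to $C(y,y)$ and not to $C(p,y)$.

\begin{prop}
\label{prop:hier}
The splitting time is a hierarchy. If any two distinct points of a set $Y\subseteq X$ have the same splitting time $t$, then $\card Y\leq M(X)$.
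\end{prop}
\begin{proof}
Let $y\neq p$. Proposition~\ref{prop:basic}(ii) and induction on $s$ show that $\gamma_p(s)$ is defined and equal to $\gamma_y(s)$ for all $s\leq\sigma(y,p)$. Hence $\sigma(p,y)=\sigma(y,p)$.

In \eqref{eq:ultra} we may assume that the three points are distinct. Let $t$ be the minimum on the right. The three geodesics agree up to and including time $t$, and at each earlier time the three cones agree. Thus $\sigma(y,q)\geq t$.

Finally, the geodesics to the points $y\in Y$ pass through one vertex $v$ at time $t$, and the cones $C(y,v)$ are pairwise distinct.
\end{proof}

\section{Hierarchies and Property A}

Here we give a criterion for Property~A that applies to any hierarchy. Cones play no part in it. For integers $M\geq1$ and $r\geq2$ put
\begin{equation*}
  \delta(r)=\frac{2\log\left(M(8r+2)^M\right)}{r-1}, \qquad
  \eps(r)=2\sum_{j\geq0}\delta(3^jr).
\end{equation*}
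For fixed $M$ we have $\eps(r)=O(r^{-1}\log r)$, so $\eps(r)\to0$ as $r\to\infty$.

\begin{thm}
\label{thm:crit}
Let $\sigma$ be a hierarchy on a graph $X$, and let $M,K\geq1$ and $r\geq2$ be integers. Assume the following.
\begin{itemize}
\item[(a)] A set on whose pairs of distinct points $\sigma$ is constant has at most $M$ elements.
\item[(b)] For all $y\in X$ and $R\in\N$, the function $\sigma(y,\cdot)$ takes at most $(2R+2)^M$ values on $B(y,R)$.
\item[(c)] There are no vertices $y,p_0,\dots,p_{K-1}$ with $0<d(y,p_j)\leq6\cdot3^jr$ for all $j$ and
\begin{equation*}
  \sigma(y,p_0)<\sigma(y,p_1)<\dots<\sigma(y,p_{K-1}).
\end{equation*}
\end{itemize}
Then there are probability measures $\xi_x$ satisfying \eqref{eq:A} with $S=3^Kr$ and $\eps=\eps(r)$.
\end{thm}

Two familiar devices enter the proof. One is to select from a finite set its first element in a common random order \cite{broder}. The other is to average over a nested family of sets so that the ratios of their cardinalities telescope, as in \cite{sw}. Stable selection of a branching point in a tree also occurs in private algorithms for the interior point problem \cite{bnsv}.

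\begin{proof}[Proof of Theorem~\ref{thm:crit}]
We will construct a random map $f\colon X\to X$ that moves points by at most $3^Kr$, and takes different values at two given neighbors with probability at most $\eps(r)/2$. It then suffices to let $\xi_x$ be the distribution of $f(x)$. The value $f(x)$ is found by shrinking a set $T$ of targets in $K$ stages. A single stage is described by the next lemma.

\begin{lem}
\label{lem:step}
Assume \textup{(a)} and \textup{(b)}. Let $T\subseteq X$, let $\rho\geq2$ be an integer, and let $U=\{\,x\in X:d(x,T)\leq\rho\,\}$. There is a random assignment of a pair $(t,Q)$ to each $x\in U$ with these properties:
\begin{enumerate}
\item there are $y$, $p\in T\cap B(x,3\rho)$, possibly equal, with $t=\sigma(y,p)$ and $Q=[y]_t$;
\item two given adjacent points of $U$ receive different pairs with probability at most $\delta(\rho)$.
\end{enumerate}
\end{lem}
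\begin{proof}
For $x\in U$ and an integer $0\leq s\leq\rho$, let $\A(x,s)$ be the set of pairs $(t,[y]_t)$, where $t=\sigma(y,p)$ and
\begin{equation}
\label{eq:cand}
  y,p\in T\cap B(x,2\rho+s), \qquad
  \sigma(y,u)\geq t \quad\text{for all $u\in T\cap B(x,2\rho-s)$.}
\end{equation}
The set $\A(x,0)$ is nonempty: take a pair $y$, $p$ minimizing $\sigma$ on the nonempty finite set $T\cap B(x,2\rho)$. Enlarging the first ball in \eqref{eq:cand} and shrinking the second can only admit more pairs. Hence
\begin{equation}
\label{eq:nest}
  \A(x,s)\subseteq\A(x',s+1), \quad\text{if $x$, $x'\in U$, $d(x,x')\leq1$ and $s<\rho$.}
\end{equation}

We claim that
\begin{equation}
\label{eq:count}
  \card\A(x,\rho)\leq M(8\rho+2)^M.
\end{equation}
Fix $u\in T\cap B(x,\rho)$, and let $y$, $p$ and $t$ satisfy \eqref{eq:cand} with $s=\rho$. Then $\sigma(u,y)\geq t$, and so $\sigma(u,p)\geq t$ by \eqref{eq:ultra}. Again by \eqref{eq:ultra}, the smaller of these two numbers is at most $t$. Thus one of them equals $t$. Since $y$ and $p$ lie in $B(u,4\rho)$, condition (b) leaves at most $(8\rho+2)^M$ possibilities for $t$.

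If $t=\infty$, the class is $\{u\}$. If $t$ is finite and $[y]_t$, $[y']_t$ are distinct classes that occur, then $\sigma(y,y')\leq t$. Also $\sigma(y,y')\geq t$, since $\sigma(u,y)$ and $\sigma(u,y')$ are both at least $t$. By (a), at most $M$ classes occur with a given $t$. This proves \eqref{eq:count}.

Give the countably many pairs $(t,[y]_t)$ independent labels, uniformly distributed in $[0,1]$. Independently choose $s$ uniformly from $\{1,\dots,\rho-1\}$. Assign to $x$ the element of $\A(x,s)$ with the least label. Property (i) holds by construction.

Let $x$, $x'\in U$ be adjacent, and write $a_s=\card\A(x,s)$. By \eqref{eq:nest}, both $\A(x,s)$ and $\A(x',s)$ contain $\A(x,s-1)$ and are contained in $\A(x,s+1)$. So $x$ and $x'$ receive the same pair whenever the least label of $\A(x,s+1)$ falls in $\A(x,s-1)$. The probability that they receive different pairs is therefore at most
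\begin{equation*}
  \frac1{\rho-1}\sum_{s=1}^{\rho-1}\left(1-\frac{a_{s-1}}{a_{s+1}}\right)
  \leq\frac1{\rho-1}\sum_{s=1}^{\rho-1}\log\frac{a_{s+1}}{a_{s-1}}
  \leq\frac{2\log a_\rho}{\rho-1}\leq\delta(\rho). \qedhere
\end{equation*}
\end{proof}

Returning to the theorem, put $r_j=3^jr$. For every $x$ we define random sets $X=T_0(x)\supseteq T_1(x)\supseteq\dots\supseteq T_K(x)$ with
\begin{equation}
\label{eq:near}
  d(x,T_j(x))\leq r_j.
\end{equation}
At stage $j$, where $0\leq j<K$, draw the labels and the integer $s$ of the lemma for $\rho=r_j$. They are drawn independently of the earlier stages, and are shared by all $x$. Let $(t_j,Q_j)$ be the pair assigned to $x$ when $T=T_j(x)$, and set
\begin{equation}
\label{eq:next}
  T_{j+1}(x)=\{\, y\in T_j(x)\cap Q_j :
     \text{$\sigma(y,p)=t_j$ for some $p\in B(y,6r_j)$} \,\}.
\end{equation}
This set contains the point $y$ of Lemma~\ref{lem:step}(i), so \eqref{eq:near} holds for $j+1$. For a fixed $x$, each stage has finitely many possible outcomes.

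We show that $T_K(x)$ is a single point. It is nonempty, and if some $t_j$ is infinite it lies in the singleton $Q_j$. Suppose that $t_0,\dots,t_{K-1}$ are all finite. For $j<K-1$, the number $t_{j+1}$ is the value of $\sigma$ on two points of $T_{j+1}(x)\subseteq Q_j$. Since $Q_j$ is a class at time $t_j$, we have $t_{j+1}>t_j$. Now take $y\in T_K(x)$. It lies in every $T_{j+1}(x)$, so \eqref{eq:next} provides points $p_j\in B(y,6r_j)$ with $\sigma(y,p_j)=t_j$. This contradicts (c).

Let $f(x)$ be the unique point of $T_K(x)$. Then $d(x,f(x))\leq3^Kr$ by \eqref{eq:near}. The right side of \eqref{eq:next} depends on $x$ only through $T_j(x)$, $t_j$ and $Q_j$. Let $x$ and $x'$ be adjacent, and condition on any outcome of the stages before $j$ for which $T_j(x)=T_j(x')$. Both points lie within $r_j$ of this common set. By Lemma~\ref{lem:step}(ii), the conditional probability that $T_{j+1}(x)\neq T_{j+1}(x')$ is at most $\delta(r_j)$. Summing over $j$, the probability that $f(x)\neq f(x')$ is at most $\eps(r)/2$.
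\end{proof}

\begin{rem}
Conditions (a) and (b) alone give no bound on $S$. In the Cayley graph of $SL_2(\Z/3^n\Z)$ with respect to the two elementary matrices, let $\sigma(y,p)$, for $y\neq p$, be the largest $t$ with $y\equiv p \pmod{3^t}$. An integer matrix of word length at most $R$ has entries of absolute value at most $2^R$, so $\sigma(y,p)\leq d(y,p)$. Thus (a) and (b) hold with $M=27$ for every $n$. By Selberg's theorem these graphs are expanders, so for small $\eps$ no single $S$ serves in \eqref{eq:A} for all of them.
\end{rem}

\section{Behavior of cones along a geodesic}

It remains to verify (b) and (c) for the splitting time. Both will come from a combinatorial property of finite sets of integers.

\begin{defn}
A family $(E_i)$ of finite subsets of $\N$ has \emph{width at most $M$} if, for every $t\in\N$, the set
\begin{equation*}
  \{\, \max(E_i\cap[0,t]) : E_i\cap[0,t]\neq\emptyset \,\}
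\end{equation*}
has at most $M$ elements.
\end{defn}

Fix $y\in X$, and write $n=d(o,y)$ and $v_t=\gamma_y(t)$. For $p\neq y$, call $t\in\{1,\dots,n\}$ a {\it miss\/} for $p$ if $d(p,v_t)\geq d(p,v_{t-1})$, that is, if the $t$-th step toward $y$ does not approach $p$. Let $E(p)$ consist of the misses for $p$ together with the splitting time $\sigma(y,p)$.

\begin{prop}
\label{prop:width}
The least element of $E(p)$ is $\sigma(y,p)$, and
\begin{equation*}
  \card E(p)\leq2d(y,p)+1.
\end{equation*}
The family $(E(p))_{p\neq y}$ has width at most $M(X)$.
\end{prop}
\begin{proof}
If $t$ is a miss for $p$, then $C(p,v_{t-1})\neq C(y,v_{t-1})$ by Proposition~\ref{prop:basic}(ii). Hence $\sigma(y,p)<t$, which is the first assertion. Next,
\begin{equation*}
  \sum_{t=1}^n\bigl(1+d(p,v_t)-d(p,v_{t-1})\bigr)=n+d(p,y)-d(p,o)\leq2d(y,p).
\end{equation*}
The summands are non-negative, and are at least $1$ at each miss. This bounds $\card E(p)$.

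For the width it is enough to consider $0\leq t\leq n$. Let $p$ and $q$ be vertices other than $y$ with $C(p,v_t)=C(q,v_t)$. As there are at most $M(X)$ cones at $v_t$, we need only show that $E(p)\cap[0,t]$ and $E(q)\cap[0,t]$ are both empty or have the same maximum.

For $s\leq t$, the vertex $v_s$ lies in $C(p,v_t)$ if and only if $d(p,v_s)=d(p,v_t)+t-s$. This happens exactly when $p$ has no miss in $(s,t]$. So if one of $p$, $q$ has a miss in $[0,t]$, then both do, and their last such misses coincide. By the first assertion, this miss is the maximum of both sets.

If neither has a miss in $[0,t]$, then $v_0,\dots,v_t$ all lie in the common cone. Proposition~\ref{prop:basic}(i) gives $C(p,v_s)=C(q,v_s)$ for all $s\leq t$. By Definition~\ref{def:split}, the times $\sigma(y,p)$ and $\sigma(y,q)$ are then either equal or both greater than $t$.
\end{proof}

We exploit bounded width by induction, using the following observation.

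\begin{lem}
\label{lem:gap}
Let $(E_i)$ have width at most $M$, and let $E$ be a nonempty member of the family. Let $J$ be an interval of integers, disjoint from $E$ and lying above $\min E$. Then $(E_i\cap J)$ has width at most $M-1$.
\end{lem}
\begin{proof}
It is enough to test $t\in J$. If $E_i\cap J\cap[0,t]$ is nonempty, its maximum equals $\max(E_i\cap[0,t])$ and lies in $J$. The number $\max(E\cap[0,t])$ is defined and does not lie in $J$. So at most $M-1$ of the maxima for the original family lie in $J$.
\end{proof}

Given positive integers $k_0,k_1,\dots$, define functions $g_M\colon\N\to\N$ by
\begin{equation}
\label{eq:g}
  g_0(a)=a+1, \qquad
  g_M(a)=\underbrace{g_{M-1}\circ\dots\circ g_{M-1}}_{\text{$k_a$ times}}(a+1).
\end{equation}
By induction, $g_M(a)>a$ for all $M$ and $a$.

\begin{prop}
\label{prop:comb}
Let $M\in\N$.
\begin{enumerate}
\item If a family has width at most $M$ and each member has at most $k$ elements, then its union has at most $(k+1)^M-1$ elements.
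\item Let $a\in\N$. There is no family of nonempty sets $E_j$, $a\leq j<g_M(a)$, of width at most $M$, such that $\card E_j\leq k_j$ and $\min E_j$ is strictly increasing in $j$.
\end{enumerate}
\end{prop}
\begin{proof}
Every member of a family of width $0$ is empty, so both statements hold for $M=0$. Let $M\geq1$ and assume them for $M-1$.

In (i) we may assume that the union is nonempty. Choose a member $E$ containing its least element. The rest of the union lies in at most $k$ intervals disjoint from $E$, one following each element of $E$. By Lemma~\ref{lem:gap} and the inductive hypothesis, the size of the union is at most
\begin{equation*}
  k+k\left((k+1)^{M-1}-1\right)=k(k+1)^{M-1}\leq(k+1)^M-1.
\end{equation*}

For (ii), suppose that such a family is given. Put $a_0=a+1$ and $a_i=g_{M-1}(a_{i-1})$ for $1\leq i\leq k_a$, so that $a_{k_a}=g_M(a)$. The $k_a$ intervals
\begin{equation*}
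  J_i=[\,\min E_{a_{i-1}},\ \min E_{a_i-1}\,], \quad 1\leq i\leq k_a,
\end{equation*}
are pairwise disjoint and lie above $\min E_a$. The set $E_a$ has at most $k_a-1$ elements besides its minimum, so it is disjoint from some $J_i$. For $a_{i-1}\leq j<a_i$, the set $E_j\cap J_i$ has the same minimum as $E_j$. By Lemma~\ref{lem:gap} these sets form a family of width at most $M-1$. Since $a_i=g_{M-1}(a_{i-1})$, this contradicts the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M=M(X)$. We have seen that the degree of $X$ is at most $M$. Given $\eps>0$, choose $r\geq2$ with $\eps(r)\leq\eps$. Put $k_j=12\cdot3^jr+1$ and $K=g_M(0)$. We check the hypotheses of Theorem~\ref{thm:crit} for the splitting time.

Condition (a) is Proposition~\ref{prop:hier}. For (b), fix $y$ and apply Proposition~\ref{prop:comb}(i) to the sets $E(p)$ with $0<d(y,p)\leq R$. By Proposition~\ref{prop:width} we may take $k=2R+1$. So $\sigma(y,\cdot)$ takes at most $(2R+2)^M-1$ finite values on $B(y,R)$, in addition to the value $\infty$.

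If $y,p_0,\dots,p_{K-1}$ violated (c), then by Proposition~\ref{prop:width} the sets $E_j=E(p_j)$ would have width at most $M$, cardinalities at most $k_j$, and strictly increasing minima. Proposition~\ref{prop:comb}(ii), with $a=0$, rules this out.

Thus \eqref{eq:A} holds with $S=3^Kr$, which depends only on $M$ and $\eps$.
\end{proof}

\section{The case of groups}

An action of a group on a graph is {\it proper\/} if the vertex stabilizers are finite. We do not require cocompactness. To pass from graphs to groups we use the following form of the criterion for exactness.

\begin{prop}[\cite{gk,ozawa}]
\label{prop:kernel}
A countable group $\Gamma$ is exact if and only if, for every finite $F\subseteq\Gamma$ and every $\eta>0$, there is a positive definite kernel $u$ on $\Gamma\times\Gamma$ such that $|1-u(g,h)|<\eta$ whenever $g^{-1}h\in F$, and such that $\{\,g^{-1}h:u(g,h)\neq0\,\}$ is finite. \qed
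\end{prop}

\begin{thm}
\label{thm:group}
A group that acts properly on a graph with boundedly many cones is exact.
\end{thm}
\begin{proof}
The group is countable, since the graph is. Take measures $\xi_x$ as in \eqref{eq:A}, and put
\begin{equation*}
  u(g,h)=\bigl\langle\,\xi_{go}^{1/2},\,\xi_{ho}^{1/2}\,\bigr\rangle_{\ell^2(X)}.
\end{equation*}
This kernel is positive definite. It vanishes unless $d(o,g^{-1}ho)\leq2S$, which confines $g^{-1}h$ to a finite set. Moreover,
\begin{equation*}
  0\leq1-u(g,h)=\tfrac12\bigl\|\xi_{go}^{1/2}-\xi_{ho}^{1/2}\bigr\|_2^2
  \leq\tfrac12\|\xi_{go}-\xi_{ho}\|_1\leq\tfrac12\,\eps\,d(o,g^{-1}ho).
\end{equation*}
As $\eps$ is arbitrary, Proposition~\ref{prop:kernel} applies.
\end{proof}

Combining this theorem with the three propositions of the appendix, we obtain the following statement, which contains Corollary~\ref{cor:main}.

\begin{cor}
\label{cor:list}
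A group is exact in each of the following cases:
\begin{enumerate}
\item it acts properly on a bounded degree graph with FFTP;
\item it acts properly on a bounded degree graph with stable intervals in the sense of Lang \cite{lang};
\item it has a finite generating set for which the Cayley graph is bipartite and the language of all geodesic words is regular. \qed
\end{enumerate}
\end{cor}

By \cite{ccg}, case (i) covers all bounded degree graphs that are weakly modular or have convex balls, among them Helly graphs and the $1$-skeleta of systolic complexes. In the other direction, a non-exact group, such as those of \cite{osajda}, cannot be a subgroup of any group in the list.

\begin{rem}
Two things are left open. First, we have not removed the parity assumption from (iii). In a graph with odd cycles, the vertices of $C(y,v)$ alone need not distinguish the neighbors of $v$ that are closer to $y$ from those at the same distance, and the proof of Proposition~\ref{prop:basic}(ii) breaks down. No parity assumption is needed in (i) or (ii). Second, the recursion \eqref{eq:g} is of Ackermann type. For fixed $M$ our bound on $S$ is primitive recursive in $\lceil1/\eps\rceil$, but it is far too large to give positive Hilbert space compression. Nor does the argument bound the asymptotic dimension.
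\end{rem}

\section{Appendix}

The facts below are standard for cones consisting of vertices \cite{cannon,ns,lang}. Since our cones also contain midpoints, we supply the proofs.

Let $I(y,u)$ be the set of vertices lying on geodesics from $y$ to $u$. Following Lang, a graph has {\it $\beta$-stable intervals\/} if, whenever $u$ and $u'$ are adjacent, every vertex of $I(y,u)$ is within distance $\beta$ of $I(y,u')$. From FFTP we use only that every vertex of the given non-geodesic path is within distance $k$ of a vertex of the shorter one. This holds, for a suitable $k$, under both the synchronous and the asynchronous definition.

\begin{prop}
\label{prop:fftp}
A graph having FFTP with constant $k$ has $2k$-stable intervals.
\end{prop}
\begin{proof}
Let $v\in I(y,u)$, and let $u'$ be adjacent to $u$. A geodesic from $y$ to $u$ through $v$, followed by the edge $uu'$, has length at most $d(y,u')+2$. After at most two shortenings it becomes a geodesic from $y$ to $u'$, and this geodesic has a vertex within $2k$ of $v$.
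\end{proof}

\begin{prop}
\label{prop:stable}
If $X$ has $\beta$-stable intervals and every ball of radius $\beta$ has at most $N$ vertices, then $M(X)\leq3^N$.
\end{prop}
\begin{proof}
Fix $v$, and put $\varphi_y(z)=d(y,z)-d(y,v)$. Then $z\in C(y,v)$ if and only if $\varphi_y(z)=d(v,z)$. The function $\varphi_y$ vanishes at $v$ and changes by $-1$, $0$ or $1$ along each edge. It therefore has at most $3^N$ possible restrictions to $B(v,\beta)$. Assume that $\varphi_y=\varphi_p$ on this ball. We show that $C(y,v)=C(p,v)$.

Let $u$ be a vertex in both cones, and let $z$ be a neighbor of $u$. Since $v\in I(y,u)$, there is a vertex $w\in I(y,z)\cap B(v,\beta)$. Hence
\begin{equation*}
  \varphi_y(z)=\varphi_y(w)+d(w,z)=\varphi_p(w)+d(w,z)\geq\varphi_p(z).
\end{equation*}
By symmetry, $\varphi_y(z)=\varphi_p(z)$. Every vertex of a cone other than $v$ has a neighbor in that cone which is closer to $v$. Induction on the distance from $v$ now shows that the two cones have the same vertices, and that $\varphi_y=\varphi_p$ at these vertices and at their neighbors.

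If the midpoint $m$ of an edge $uz$ belongs to one of the cones, then so does an endpoint of that edge nearest to $v$. Thus $\varphi_y$ and $\varphi_p$ agree at $u$ and at $z$. Since $\varphi_y(m)=\frac12+\min\{\varphi_y(u),\varphi_y(z)\}$, and likewise for $p$, they agree at $m$. So $m$ belongs to both cones.
\end{proof}

\begin{prop}
\label{prop:regular}
A bipartite Cayley graph whose geodesic words form a regular language has boundedly many cones.
\end{prop}
\begin{proof}
We first check that a cone $C(y,v)$ is determined by its vertices. Let $m$ be the midpoint of an edge $uz$. By parity we may assume that $d(v,z)=d(v,u)+1$. If $z\in C(y,v)$, then $m\in C(y,v)$, because $m$ lies on a geodesic from $v$ to $z$. Conversely, if $m\in C(y,v)$, then $u\in C(y,v)$ and $d(y,z)\geq d(y,u)$. Parity gives $d(y,z)=d(y,u)+1$, so $z\in C(y,v)$.

By homogeneity it suffices to count the cones at the identity $e$. Let $w$ be a geodesic word for $y^{-1}$. The vertices of $C(y,e)$ are the elements represented by the words $w'$ for which $ww'$ is geodesic. This set depends only on the state reached after reading $w$ in a deterministic finite automaton for the geodesic language.
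\end{proof}

\end{document}
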